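\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tl}{\tilde{\ell}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\plog}{\mathrm{poly}(\log n)}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\con}{\mathsf{congestion}}
\newcommand{\dil}{\mathsf{dilation}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\flow}{flow}
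\DeclareMathOperator{\cg}{cong}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\vol}{vol}

\title{Hop-Constrained Tree Flow Sparsifiers in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that routing under a hop constraint is described, up to $\plog$ factors, by $O(\log n)$ trees, and that these trees can be found in nearly linear time.

Concretely, take an undirected capacitated network with $m$ edges and any hop bound $h$. In $m\cdot\plog$ time we sample a single tree and a node set $U$ that contains each node with probability at least $3/4$. Every demand on $U$ that can be routed over $h$-hop paths can be routed in the tree. Every demand that can be routed in the tree can be routed obliviously in the network over paths of $h\cdot\plog$ hops. Both directions lose a $\plog$ factor in congestion.

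This gives the first nearly linear time construction of a hop-constrained oblivious routing with polylogarithmic guarantees. Earlier constructions take a large polynomial time, or take $\poly(h)\cdot m^{1+o(1)}$ time and lose $n^{o(1)}$ factors. It also gives a $\plog$-approximation of the optimal completion time of any $k$ packets in $(m+k)\cdot\plog$ time. For unit capacities it gives routing tables of $\plog$ bits per edge that are $\plog$-competitive in $(congestion+dilation)$.
\end{abstract}

\section{Introduction and Related Work}
This paper is about the following task.

\begin{center}
\begin{minipage}{0.85\textwidth}
\emph{An undirected network with $n$ nodes and $m$ edges is given in advance. Packets arrive later, and each picks its path without knowing about the others. The network should be preprocessed quickly, each node should store little, and every set of packets should be delivered almost as fast as under the best centrally planned schedule.}
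\end{minipage}
\end{center}

If only the load on the edges matters, one object underlies the solution: a tree that approximates all flows in the network. We construct the corresponding object for the case where the lengths of the paths matter too.

\subsection{Background on routing}
\paragraph{Congestion and dilation:} The $\con$ of a set of paths is the largest load of an edge relative to its capacity. Its $\dil$ is the largest number of hops on a path. With unit capacities, the best schedule along given paths takes $\Theta(\con+\dil)$ steps~\cite{LMR94}, so the task is to choose good paths.

\paragraph{Oblivious routing:} An oblivious routing fixes a distribution over paths for every pair of nodes. It cannot be competitive in $\con+\dil$ without an estimate $h$ of the optimal dilation (see~\cite{GHZ21}). An \emph{$h$-hop oblivious routing} receives this estimate. It uses paths of at most $\beta h$ hops, and on every demand its congestion is at most $\alpha$ times the best congestion achievable with $h$-hop paths. One calls $\beta$ the hop stretch and $\alpha$ the congestion approximation.

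\subsection{Prior work on oblivious routing}
\paragraph{Congestion only:} R\"acke~\cite{Rac02} showed that every network has a \emph{tree flow sparsifier}, a single tree that predicts the optimal congestion of every demand up to a $\plog$ factor. Such a tree can be computed in nearly linear time~\cite{RST14,Pen16}. It yields an oblivious routing, and it is the basis of routing tables with $\plog$ bits per edge~\cite{RS19,CR20}. None of these results controls dilation.

\paragraph{Congestion and dilation:} Ghaffari, Haeupler, and Zuzic~\cite{GHZ21} proved that $h$-hop oblivious routings with $\alpha,\beta=\plog$ exist. They build on partial tree embeddings for hop-constrained distances~\cite{HHZ21}, which were sharpened in~\cite{Fil21}. The best published bounds we know are $\alpha=\tO(\log^2 n)$ and $\beta=\tO(\log^5 n)$, up to $\log\log n$ factors, due to Filtser and Zuzic~\cite{FZ26}. These routings lead to universally optimal distributed algorithms in known topologies~\cite{HWZ21}. They come from linear programming duality, take polynomial time to build, and are not compact.

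\paragraph{Fast and compact constructions:} Haeupler, R\"acke, and Ghaffari~\cite{HRG22} introduced hop-constrained expander decompositions. They obtained a construction in $\poly(h)\cdot m^{1+o(1)}$ time and compact tables, at the price of $n^{o(1)}$ factors in the guarantees. Later work~\cite{HHT24,HHL24,HJL25} improved these decompositions and removed the dependence on $h$ from several flow problems. For example, \cite{HHL24} gives a $2^{\poly(1/\eps)}$-approximation for $k$-commodity flow in $(m+k)^{1+\eps}$ time. All of these algorithms have superpolylogarithmic overhead. To our knowledge, polylogarithmic $\alpha$ and $\beta$ had not been achieved together with nearly linear time, or together with polylogarithmic tables.

\paragraph{Are trees ruled out?} It is shown in~\cite{GHZ21} that routing along trees that contain all nodes cannot give good $\alpha$ and $\beta$. That paper uses distributions over partial trees instead. It points out that these are not competitive by themselves, even for demands whose endpoints lie in the trees. Its final routing therefore conditions on auxiliary paths that are sampled separately for each pair. This leaves open whether R\"acke's theorem has a hop-constrained counterpart.

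\subsection{Our contribution}
We show that it does, once a small fraction of the nodes may be left out.

\begin{theorem}[Informal]
For every network, $h$, and $\eps$, one can sample in $m\cdot\plog$ time a tree and a node set $U$ that contains each node with probability at least $1-\eps$. For all demands on $U$, the tree determines the optimal $h$-hop congestion up to a factor $\plog$, with hop stretch $\plog/\eps$.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}, which allows arbitrary edge lengths in place of hops. Since $O(\log n)$ samples cover all pairs of nodes, we obtain three consequences.
\begin{enumerate}
\item An $h$-hop oblivious routing with $\alpha,\beta=\plog$ can be built in nearly linear time, for every $h$ (Corollary~\ref{cor:routing}).
\item The optimal completion time of any $k$ packets can be approximated within $\plog$ in time nearly linear in $m+k$. Labels of $\plog$ bits on the endpoints suffice for this (Corollary~\ref{cor:estimate}).
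\item Every unit-capacity network has routing tables of $\plog$ bits per edge that implement an $h$-hop oblivious routing with $\alpha,\beta=\plog$ (Corollary~\ref{cor:tables}).
\end{enumerate}

There are three limitations. Our polylogarithmic factors are much larger than those of~\cite{GHZ21,FZ26}. After the nearly linear preprocessing, listing one path takes nearly linear time; the tables remove this cost, but take polynomial time to compute. Finally, our algorithm is centralized.

\section{Preliminaries}

\paragraph{General:} From now on $\tO(\cdot)$ hides $\plog$ factors, and $n$ is assumed to be large. ``With high probability'' means with probability $1-n^{-C}$ for any desired constant $C$. Length bounds are at most $\poly(n)$, so failure probabilities are absorbed in bounds of the form $\ell_e/h$. We use real arithmetic. Inequalities between vectors are entrywise, and $x(S)=\sum_{v\in S}x_v$.

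\paragraph{Graphs:} A graph $G=(V,E,c,\ell)$ is a connected undirected multigraph with $m\le\poly(n)$ edges. Its \textbf{capacities} satisfy $1/\poly(n)\le c_e\le\poly(n)$ and its \textbf{lengths} satisfy $1\le\ell_e\le\poly(n)$. Hop constraints are the case $\ell\equiv1$. The set of edges leaving $S$ is $\delta(S)$. Paths need not be simple, and $\flow(p)\in\R^E$ counts how often $p$ uses each edge.

\paragraph{Demands:} A \textbf{demand} $\D$ assigns a nonnegative amount to each unordered pair of nodes. We write $|\D|$ for the total amount, $\D(v)$ for the amount at $v$, and $\D[S]$ for the amount on pairs with exactly one end in $S$. A \textbf{routing scheme} $R$ assigns to pairs $s,t$ a distribution $R_{s,t}$ over paths between them. Its congestion $\cg(\D,R)$ is the least $\lambda$ with $\sum_{s,t}\D_{s,t}\,\E\flow(R_{s,t})\le\lambda c$. The minimum over all schemes with paths of length at most $h$ is $\opt^{(h)}(\D)$.

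\paragraph{Single-commodity flows:} Orient the edges arbitrarily. A flow $f\in\R^E$ has net outflow $\partial f\in\R^V$, congestion $\max_e|f_e|/c_e$, and cost $\sum_e\ell_e|f_e|$.

\paragraph{Trees:} A \textbf{tree} is a laminar family $\calS$ of subsets of $V$ that contains all singletons. Its depth is the largest number of sets containing one node. Given capacities $\cp(S)\ge0$, the congestion of $\D$ in the tree is
\[
\load(\D)=\max_{S\in\calS}\ \D[S]/\cp(S),\qquad\text{where }0/0=0 .
\]

\subsection{Tools from prior work}
The following results hold for polynomially bounded weights. The first two algorithms succeed with high probability.

\begin{theorem}[\cite{RST14,Pen16}]\label{thm:rst}
Given a capacitated graph, possibly disconnected, one can compute in $\tO(m)$ time a tree $\calS$ of polylogarithmic depth whose maximal sets are the components. Every demand with $\D[S]\le c(\delta(S))$ for all $S\in\calS$ can be routed with congestion $\rho=\plog$.
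\end{theorem}

\begin{theorem}[\cite{SW19}, weighted version]\label{thm:sw}
Let $W$ be a weighted graph with $m$ edges, loops allowed, and let $\vol$ denote weighted degree. In $\tO(m/\phi)$ time one can partition its nodes so that the edges between parts weigh $\tO(\phi)\cdot\vol(W)$. For every part $X$ and $S\subseteq X$, the edges between $S$ and $X\setminus S$ weigh at least $\phi\min\{\vol(S),\vol(X\setminus S)\}$.
\end{theorem}

\begin{theorem}[\cite{Bar96,MPX13}]\label{thm:ldd}
Given edge weights $w\ge0$, one can sample in $\tO(m)$ time a partition of $V$ in which nodes of the same part have $w$-distance at most $1$. Each edge $e$ joins different parts with probability $O(\log n)\cdot w_e$.
\end{theorem}

We also use dynamic trees~\cite{ST83}. They decompose a flow, deterministically and in $O(m\log n)$ time, into at most $m$ cycles and simple paths from nodes of positive outflow to nodes of negative outflow. They report the amount, the first and last edge, and the length of each path. By replaying the decomposition we can list any one path, or evaluate all paths under new edge weights, in the same time.

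\subsection{Hop-constrained tree flow sparsifiers}

\begin{definition}\label{def:sparsifier}
An \textbf{$h$-hop tree flow sparsifier} with \textbf{congestion approximation} $\alpha$ and \textbf{hop stretch} $\beta$ consists of a set $U\subseteq V$, a tree $\calS$ with capacities, and a routing scheme $R$ defined on all pairs of finite load, such that:
\begin{enumerate}
\item Every demand $\D$ on pairs from $U$ has $\load(\D)\le\alpha\cdot\opt^{(h)}(\D)$.
\item All paths of $R$ have length at most $\beta h$, and every demand $\D$ of finite load has $\cg(\D,R)\le\alpha\cdot\load(\D)$.
\end{enumerate}
\end{definition}

\section{Hop-Constrained Tree Flow Sparsifiers: A Technical Overview}
Our main result is the following.

\begin{theorem}\label{thm:main}
Given $G$, $h\ge1$, and $1/n\le\eps\le1/2$, a randomized algorithm computes $(U,\calS,\cp,R)$ in $\tO(m)$ time such that $\Pr[v\in U]\ge1-\eps$ for every node $v$. With high probability the output is an $h$-hop tree flow sparsifier of depth $O(\log n)$, with congestion approximation $\plog$ and hop stretch $\plog/\eps$. The capacities are $\cp(S)=c(\delta(S)\setminus F)$ for an edge set $F$ that is also computed. A path of $R$ can be sampled in $\tO(m)$ time.
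\end{theorem}

Section~\ref{sec:delete} builds the tree, given an oracle for a flow problem. Section~\ref{sec:lift} chooses $U$ and derives the consequences. Section~\ref{sec:compute} implements the oracle.

\subsection{Excluding nodes is necessary}
Let $G$ be a path with unit lengths and let $h=1$. Two adjacent nodes of $U$ have finite load. Hence so do the two ends of any run of consecutive nodes of $U$, and $R$ must join them with at most $\beta$ hops. A fixed run of $\lfloor1/(2\eps)\rfloor$ nodes lies in $U$ with probability at least $1/2$. So the dependence $\beta=\Omega(1/\eps)$ cannot be avoided.

\subsection{An overview of the construction}
The key step is to delete a few random edges, so that \emph{whatever can still be routed can be routed along short paths}. The short paths may use deleted edges.

\begin{lemma}[Deletion lemma]\label{lem:delete}
Given $G$ and $h\ge1$, one can sample in $\tO(m)$ time a set $F\subseteq E$ with $\Pr[e\in F]\le\ell_e/h$, and a tree $\calS$ of depth $O(\log n)$ whose maximal sets are the components of $G-F$. Let $\cp(S)=c(\delta(S)\setminus F)$. With high probability there are a routing scheme $R$ in $G$, defined on the pairs connected in $G-F$, and vectors $\omega_v\in\R^E_{\ge0}$ such that, for some fixed $\kappa=\plog$:
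\begin{itemize}
\item[(a)] All paths of $R$ have length at most $\kappa h$, and $\cg(\D,R)\le\kappa\cdot\load(\D)$ for every $\D$ of finite load.
\item[(b)] $\E\flow(R_{s,t})\le\omega_s+\omega_t$ and $\ip{\ell}{\omega_v}\le\kappa h$.
\item[(c)] In $\tO(m)$ time one can sample a path of $R$, or compute $\ip{w}{\omega_v}$ for all $v$ and a given $w\in\R^E_{\ge0}$.
\end{itemize}
\end{lemma}

A demand that can be routed in $G-F$ with congestion $1$ has load at most $1$, however long its paths are. The proof of Theorem~\ref{thm:main} has three parts.

\begin{enumerate}
\item \emph{Building the tree.} We build a hierarchy from the bottom up. When two groups of nodes cannot be linked by short paths, duality gives extra edge lengths $y$ that separate them. These are the moving cuts of~\cite{HWZ20,HRG22}. We round them by a low-diameter decomposition. An edge that is cut mainly because of $y$ moves up one level, and an edge that is cut mainly because of its own length is deleted. All levels use the same length bound, so the hop stretch does not multiply across levels. The levels are not required to be nested, an idea we take from the congestion-only hierarchy of~\cite{LRW25}.

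\item \emph{From edges to nodes.} The deletion lemma says nothing about flow paths that meet $F$. We apply it a second time with a larger bound, and keep the nodes whose routes from the first application usually avoid the second deleted set. This adapts the two-stage argument of~\cite{GHZ21}. By property (b), the test can be made per node rather than per pair.

\item \emph{Nearly linear time.} The hierarchy needs flows that are both short and uncongested. Conversely, the deletion lemma at all length scales lets us compute such flows by boosting, in the spirit of~\cite{She13,She17,Zuz23}. We resolve this circularity by adding a node adjacent to all others and halving its capacity repeatedly. A similar chain is used for spectral sparsification in~\cite{KLM14}.
\end{enumerate}

\section{Deleting Edges to Make All Routes Short}\label{sec:delete}
In this section $h\ge1$ is a power of two and $\tl\ge\ell$ is a second, polynomially bounded, length function. Paths are measured in $\ell$, while cuts are measured in $\tl$. The reader may think of $\tl=\ell$ until Section~\ref{sec:compute}. An \textbf{extension} $G^+$ of $G$ is a graph obtained by adding $\tO(m)$ nodes and edges, where each new edge has length $h$ in both $\ell$ and $\tl$.

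\begin{definition}\label{def:oracle}
An \textbf{oracle} for $(G,\tl)$ receives $h$, an extension $G^+$, disjoint node sets $X_0,X_1$ with positive weights $a$, and $\tau>0$, all polynomially bounded. With high probability it returns one of the following.
\begin{itemize}
\item A \textbf{matching}: a demand $M$ on $\tO(m)$ pairs between $X_0$ and $X_1$, with amounts at least $1/\poly(n)$, such that $M(x)\le a(x)$ and $|M|\ge\tau/8$. It can be routed in $G^+$ with congestion $O(1)$ along paths of length $O(h)$. These two constants are absolute.
\item A \textbf{cut}: edge weights $y\ge0$ and a set $Z\subseteq X_0\cup X_1$ with $\ip{c}{y}+a(Z)\le10\tau$, such that $X_0\setminus Z$ and $X_1\setminus Z$ have distance at least $6$ in $G^+$ under $\tl/h+y$.
\end{itemize}
The oracle is \textbf{explicit} if each pair of $M$ is routed on one path, and in $\tO(m)$ time we can list any one of these paths or evaluate all of them under given edge weights.
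\end{definition}

The goal of the section is the following lemma.

\begin{lemma}\label{lem:hierarchy}
With $\plog$ calls to an oracle for $(G,\tl)$ and $\tO(m)$ further time, one can sample $F$ and $\calS$ as in Lemma~\ref{lem:delete}, except that $\Pr[e\in F]\le O(\log^2n)\cdot\tl_e/h$. Properties (a) and (b) hold with a factor $\kappa=\plog$ that does not depend on the oracle. Property (c) holds if the oracle is explicit.
\end{lemma}

\subsection{Linking or separating terminals}
We first group weighted terminals into classes that are well linked inside and far from each other. This is a form of length-constrained expander decomposition~\cite{HRG22}. We use a cut-matching game with the entropy potential of~\cite{KKOV07}; see also~\cite{HHG25}. A matching may join any two current classes, so we never need to confine a flow to a cluster.

\begin{lemma}\label{lem:game}
Let the \textbf{terminals} be nodes of an extension $G^+$ with positive weights $a$ of total $A$, and let $\xi=1/\plog$. With $\plog$ oracle calls and $\tO(m)$ further time, one can partition the terminals into \textbf{classes} and find a set $Z$ of \textbf{flagged} terminals and edge weights $y\ge0$. With high probability, for $\kappa_0=\poly(\log n/\xi)$:
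\begin{enumerate}
\item $\ip{c}{y}+a(Z)\le\xi A$, and unflagged terminals in different classes have distance at least $6$ under $\tl/h+y$.
\item There are nonnegative vectors $\omega_x$ on the edges of $G^+$ with $\sum_xa(x)\omega_x\le\kappa_0c$ and $\ip{\ell}{\omega_x}\le\kappa_0h$. Any two terminals $x,x'$ of one class are joined by a random path, their \textbf{class route}, of length at most $\kappa_0h$ and expected flow at most $\omega_x+\omega_{x'}$.
\end{enumerate}
If the oracle is explicit, then $\tO(m)$ time suffices to sample a class route or to compute all $\ip{w}{\omega_x}$.
\end{lemma}

\begin{proof}
Let $N$ be the number of terminals. Put $b=\lceil\log_2 2N\rceil$, $\tau=\xi A/(10b)$, and $T=\lceil64(A/\tau)\ln N\rceil$.

\step{The game.} We maintain a weighted graph $W$ on the terminals. It consists of a loop of weight $a(x)$ at each $x$, together with all matchings found so far. While there are at most $T$ matchings, $\vol(W)\le(T+1)A$. Hence Theorem~\ref{thm:sw}, with some $\phi=1/\poly(\log n/\xi)$, partitions $W$ into classes so that the edges between classes weigh at most $\tau/64$.

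Give the classes distinct $b$-bit names. For each bit position, call the oracle on the terminals with bit $0$ and the terminals with bit $1$. If some call returns a matching, add one such matching to $W$ and recompute the classes. Otherwise, output the classes, the sum of the $b$ vectors $y$, and the union of the $b$ sets $Z$. This gives property~1.

\step{There are at most $T$ matchings.} Place a token at $x$ with probability $a(x)/A$. For each matching $M$ in turn, move it from $x$ to $x'$ with probability $M_{x,x'}/(2a(x))$. The distribution $a/A$ is stationary and each step is reversible. Let $p_x$ be the law of the token's starting point, given that it is now at $x$. Let $\mathsf H$ denote entropy. The potential $\sum_x\frac{a(x)}{A}\mathsf H(p_x)$ lies in $[0,\ln N]$. A new matching $M$ replaces $p_x$ by
\[
\Big(1-\frac{M(x)}{a(x)}\Big)p_x+\sum_{x'}\frac{M_{x,x'}}{a(x)}\cdot\frac{p_x+p_{x'}}2 .
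\]
By concavity, the potential grows by at least
\begin{equation}\label{eq:entropy}
\sum_{\{x,x'\}}\frac{2M_{x,x'}}{A}\Big[\mathsf H\Big(\frac{p_x+p_{x'}}2\Big)-\frac{\mathsf H(p_x)+\mathsf H(p_{x'})}2\Big].
\end{equation}
Consider the classes for which $M$ was found. The earlier steps move the token between these classes with total probability at most $\tau/(64A)$. Call $x$ bad if $p_x$ puts more than $1/4$ outside the class of $x$. The bad terminals weigh at most $\tau/16$. So at least $\tau/16$ of $M$ joins pairs with no bad end. The ends of such a pair lie in different classes, so $p_x$ and $p_{x'}$ have total variation distance at least $1/2$. By Pinsker's inequality the bracket in~\eqref{eq:entropy} is then at least $1/8$. Each matching thus adds at least $\tau/(64A)$ to the potential, which proves the claim.

\step{Class routes.} In a class $X$, run the lazy random walk of $W$, treating edges that leave $X$ as loops. Its stationary distribution $\pi$ is proportional to $\vol$. After $k=O(\phi^{-2}\log n)$ steps from any start, it is at each $z\in X$ with probability at least $\pi(z)/2$~\cite{SJ89}.

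To join $x$ and $x'$, draw $z\sim\pi$. Take $k$-step walks from $x$ and from $x'$, each conditioned to end at $z$. Then replace every edge of $W$ by a path from the routing of its matching. The result has length $O(kh)$. Each half has a law that is at most twice the law of the unconditioned walk. We therefore let $\omega_x$ be twice the expected flow in $G^+$ of the unconditioned walk from $x$, so that $\ip{\ell}{\omega_x}=O(kh)$.

Start mass $a(x)\le\vol(x)$ at every $x$. By stationarity, the mass that crosses an edge of $W$ in one step is at most the weight of that edge. Hence $\sum_xa(x)\omega_x\le O(kT)\cdot c$.

Finally, the conditioned walks can be sampled after $k$ matrix-vector products. The same holds for computing all $\ip{w}{\omega_x}$, once the paths of the matchings have been evaluated under $w$.
\end{proof}

\subsection{The hierarchy}
Algorithm~\ref{alg:levels} gives every edge outside $F$ a \textbf{level}. Let $\deg_i(x)$ be the capacity of the level-$i$ edges at $x$, and let $G_{\le i}$ be the subgraph of edges of level at most $i$. Both refer to the current state. Put $L=\lceil\log_2(c(E)/\min_ec_e)\rceil=O(\log n)$. We use Lemma~\ref{lem:game} with $\xi=1/(CL\log n)$ for a large constant $C$.

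\begin{algorithm}[ht]
\caption{Assign levels and delete edges.}\label{alg:levels}
Start with $F=\emptyset$ and all edges at level $0$. For $j=0,1,\dots$, as long as the level-$j$ edges have total capacity $\mu_j>0$, run \textbf{stage $j$}:
\begin{enumerate}
\item \emph{First game.} Apply Lemma~\ref{lem:game} to $G$ with weights $\deg_j$.
\item \emph{Second game.} For every $i<j$ and every component $C$ of $G_{\le i}$ with $\deg_i(C),\deg_j(C)>0$, add a node $p_{i,C}$. Join it to each $x\in C$ with $\deg_i(x)>0$ by an edge of capacity $\deg_i(x)$. Apply Lemma~\ref{lem:game} to this extension, with weights $\deg_j$ on $V$ and $\min\{\deg_i(C),\deg_j(C)\}$ on $p_{i,C}$.
\item Promote the following edges to level $j+1$, all at once:
\begin{itemize}
\item the level-$j$ edges at each node of $V$ that was flagged in either game;
\item for each flagged $p_{i,C}$, the level-$i$ edges touching $C$ if $\deg_i(C)\le\deg_j(C)$, and the level-$j$ edges touching $C$ otherwise;
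\item the level-$i$ edges at $x$, whenever the edge from $p_{i,C}$ to $x$ received $y\ge1$.
\end{itemize}
\item Let $y$ be the sum of the two games' weights on $E$. Partition $V$ by Theorem~\ref{thm:ldd} with $w=\tl/h+y$. Each edge of level at most $j$ between different parts is promoted to level $j+1$ if $y_e\ge\tl_e/h$, and is moved to $F$ otherwise. If this would promote more than $\mu_j/4$ capacity, resample the partition first.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:stages}
All levels are at most $L$, and $\Pr[e\in F]\le O(\log^2n)\cdot\tl_e/h$.
\end{lemma}
\begin{proof}
Suppose $j\le L$. The terminals of the two games weigh $O(L\mu_j)$ in total. Step 3 promotes capacity at most the sum of $\ip{c}{y}+a(Z)$ over both games. This is $O(\xi L\mu_j)\le\mu_j/4$. An edge promoted in step 4 has $w_e\le2y_e$, so one sample promotes expected capacity $O(\xi L\mu_j\log n)\le\mu_j/8$. Each sample is therefore accepted with probability at least $1/2$, and $\mu_{j+1}\le\mu_j/2$. This bounds the number of stages.

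An edge deleted in step 4 has $w_e\le2\tl_e/h$, and resampling at most doubles probabilities. So each stage deletes $e$ with probability $O(\log n)\cdot\tl_e/h$.
\end{proof}

From the start of stage $i$ on, no edge enters a level $\le i$. Hence $\deg_i$ only decreases and the components of $G_{\le i}$ only split. For $i\le j$, call $(x,i)$ and $(x',j)$ \textbf{linked} if $\deg_i(x)>0$, $\deg_j(x')>0$, and $x,x'$ lie in one component of $G_{\le i}$. A pair that is linked at some time after stage $j$ was also linked at the end of stage $j$.

\begin{lemma}\label{lem:link}
In the final state there are vectors $\Omega_{x,i}\in\R^E_{\ge0}$ and a factor $\kappa_1=O(L^2\kappa_0^2)$ such that
\[
\sum_{x,i}\deg_i(x)\,\Omega_{x,i}\le\kappa_1c\qquad\text{and}\qquad\ip{\ell}{\Omega_{x,i}}\le\kappa_1h .
\]
Every linked pair $(x,i),(x',j)$ is joined by a random path in $G$ of length at most $\kappa_1h$ and expected flow at most $\Omega_{x,i}+\Omega_{x',j}$.
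\end{lemma}
\begin{proof}
Let the pair be linked at the end of stage $j$. By step 4, $x$ and $x'$ lie in one part of that stage's partition. So their distance under $\tl/h+y$ is at most $1$ in both games.

\step{Equal levels.} Let $i=j$. By step 3, neither node was flagged. Hence they lie in one class of the first game, and we use their class route. Write $\omega^j_x$ for the vectors of this game.

\step{Different levels.} Let $i<j$, and let $C$ be the component of $G_{\le i}$ that contained $x$ and $x'$ at the start of stage $j$. The node $p=p_{i,C}$ exists. Since $\deg_i(x)$ and $\deg_j(x')$ are still positive after step 3, neither $p$ nor $x'$ was flagged, and the edge $px$ has $y<1$. So $p$ and $x'$ have distance at most $3$, and they lie in one class of the second game. Write $\hat\omega$ for the vectors of that game.

Go from $x$ to $p$ and then follow the class route to $x'$. This path lies in the extension. Whenever it passes through a new node $p_{i',C'}$, it enters from some $x_1$ and leaves to some $x_2$. The pair $(x_1,i'),(x_2,i')$ was linked at the start of stage $j$. We may therefore replace the two edges by the equal-level route from stage $i'$. This replaces length $2h$ by at most $\kappa_0h$, so the final length is $O(\kappa_0^2h)$. The routes of a second game are never used inside later routes.

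\step{The vectors.} Let $\Pi$ be the linear map that fixes the edges of $G$ and sends the new edge from $p_{i',C'}$ to $x_1$ to the vector $\omega^{i'}_{x_1}$. The path just built has expected flow at most
\[
\omega^i_x+\Pi\hat\omega_p+\Pi\hat\omega_{x'} .
\]
The map $\Pi$ increases $\ip{\ell}{\cdot}$ by a factor of at most $\kappa_0$. It sends the capacity vector of the extension to at most $(1+L\kappa_0)c$.

Start with $\Omega_{x,i}=\omega^i_x$. For each stage $j$, add $\Pi\hat\omega_{x'}$ to $\Omega_{x',j}$ for every terminal $x'\in V$. For each $p=p_{i,C}$ of that stage and every $x\in C$, add $\Pi\hat\omega_p$ to $\Omega_{x,i}$ if $\deg_i(C)\le\deg_j(C)$ held in step 2, and to $\Omega_{x,j}$ otherwise. The bound on the expected flow follows.

In $\sum_{x,i}\deg_i(x)\Omega_{x,i}$, each vector of each game appears with a coefficient that is at most the weight of its terminal. So the sum is at most $(L+1)\kappa_0(2+L\kappa_0)c$. Each $\Omega_{x,i}$ is a sum of $O(L)$ vectors of length at most $\kappa_0^2h$.
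\end{proof}

\subsection{Routing along the tree}
\begin{proof}[Proof of Lemma~\ref{lem:hierarchy}]
For $0\le i\le L+1$, let $C_i(v)$ be the component of $v$ in $G_{\le i-1}$. Thus $C_0(v)=\{v\}$, and $C_{L+1}(v)$ is a component of $G-F$. Let $\calS$ consist of these sets.

A \textbf{random port} of a set $C$ with $\cp(C)>0$ is drawn as follows. Choose $e\in\delta(C)\setminus F$ with probability $c_e/\cp(C)$. Return $(x,j)$, where $x$ is the end of $e$ in $C$ and $j$ is the level of $e$. A port of $C_i(v)$ has level at least $i$. Let $\Omega_C$ be the expectation of $\Omega_{x,j}$ over a random port, and let $\Omega_C=0$ if $\cp(C)=0$.

\step{The routing.} Let $s\ne t$ be connected in $G-F$, and let $q$ be the largest index with $C_q(s)\ne C_q(t)$. Draw a random port of each set in the sequence
\[
C_0(s),\dots,C_q(s),\ C_q(t),\dots,C_0(t).
\]
For any two consecutive ports there is an $i$ such that both have level at least $i$ and both lie in one component of $G_{\le i}$. So they are linked. Concatenate their paths from Lemma~\ref{lem:link}. The result has length $O(L\kappa_1h)$, and
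\begin{equation}\label{eq:route}
\E\flow(R_{s,t})\le2\sum_{i\le q}\big(\Omega_{C_i(s)}+\Omega_{C_i(t)}\big).
\end{equation}
Setting $\omega_v=2\sum_{i\le L}\Omega_{C_i(v)}$ gives (b).

\step{Congestion.} Every set in~\eqref{eq:route} separates $s$ from $t$. Summing over a demand $\D$, and letting $C$ range over the components of $G_{\le i-1}$, the total flow is at most
\[
2\sum_{i\le L}\sum_C\D[C]\,\Omega_C\le2\load(\D)\sum_{i\le L}\sum_C\cp(C)\,\Omega_C\le2(L+1)\load(\D)\sum_{x,j}\deg_j(x)\Omega_{x,j}.
\]
This is $O(L\kappa_1)\load(\D)\cdot c$, which gives (a).

\step{Explicit oracles.} A path consists of $\plog$ class routes, so it can be sampled in $\tO(m)$ time. Given $w$, first compute all $\ip{w}{\omega^i_x}$. Use these as the weights of the new edges to compute all $\ip{w}{\Pi\hat\omega_x}$. The values $\ip{w}{\omega_v}$ are then obtained by sums and averages over $\calS$. This gives (c).
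\end{proof}

\section{Lifting the Deletion Lemma to a Tree Flow Sparsifier}\label{sec:lift}
In this section we assume Lemma~\ref{lem:delete}. Its proof is completed in Section~\ref{sec:compute}.

\subsection{Choosing the excluded nodes}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal A$ be the output distribution of Lemma~\ref{lem:delete} for the bound $16h$, conditioned on success. Under $\mathcal A$ we have $\Pr[e\in F]\le\ell_e/(8h)$ and $\ip{\ell}{\omega_v}\le16\kappa h$. We can sample from $\mathcal A$ up to an inverse polynomial error.

\step{Construction.} Apply Lemma~\ref{lem:delete} independently with the bound $h'=2^{12}\kappa h/\eps$. Call the result $(F',\calS',\cp',R')$. This is the tree and the routing that we output. The second condition of Definition~\ref{def:sparsifier} holds with hop stretch $2^{12}\kappa^2/\eps$.

Call a sample from $\mathcal A$ \emph{bad for $v$} if $\omega_v(F')>1/8$. Draw $O(\log n)$ samples. Put $v$ in $U$ if at most a $1/16$ fraction of them are bad for $v$. By property (c) this takes $\tO(m)$ time.

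\step{Exclusion probability.} For a fixed sample, the expectation of $\omega_v(F')$ over $F'$ is at most $\ip{\ell}{\omega_v}/h'\le\eps/256$. So a sample is bad for $v$ with probability at most $\eps/32$. By Markov's inequality, $v$ is excluded with probability at most $\eps/2$, plus the sampling error.

\step{All demands on $U$.} Fix $F'$. By a Chernoff bound, with high probability every $v\in U$ satisfies
\begin{equation}\label{eq:good}
\Pr_{\mathcal A}[\text{the sample is bad for }v]\le1/8 .
\end{equation}
The rest of the argument uses only~\eqref{eq:good}, so it applies to all demands at once.

Let $\D$ be a demand on $U$ with $\opt^{(h)}(\D)=1$, and fix an optimal routing. Draw a fresh sample $(F,R)$ from $\mathcal A$. For every path $P$ of the optimal routing that avoids $F$, draw $Q\sim R_{s,t}$, where $s,t$ are the ends of $P$. If $Q$ avoids $F'$, send the amount of $P$ along $Q$. Now average over all random choices. The result is a flow in $G-F'$.

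For a fixed sample, the paths $P$ that avoid $F$ form a demand of load at most $1$. By property (a), the averaged flow has congestion at most $\kappa$.

Each $P$ avoids $F$ with probability at least $7/8$. By~\eqref{eq:good}, with probability at least $5/8$ it avoids $F$ and the sample is bad for neither $s$ nor $t$. In that case, by property (b), $Q$ meets $F'$ with probability at most $\omega_s(F')+\omega_t(F')\le1/4$. So the averaged flow carries at least $15/32>1/3$ of every entry of $\D$. It follows that $\D[S]\le3\kappa\cdot\cp'(S)$ for every $S\in\calS'$. This is the first condition of Definition~\ref{def:sparsifier}.
\end{proof}

\subsection{Putting it together: routing, completion time, and tables}
Apply Theorem~\ref{thm:main} independently $r=O(\log n)$ times with $\eps=1/4$. Let $\alpha,\beta=\plog$ be the parameters of the sparsifiers. With high probability every pair of nodes lies in the set $U$ of some sparsifier. Assign each pair to the first such sparsifier. This splits every demand as $\D=\D_1+\dots+\D_r$, and
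\begin{equation}\label{eq:split}
\Lambda_h(\D):=\sum_{i=1}^r\load_i(\D_i)\le r\alpha\cdot\opt^{(h)}(\D).
\end{equation}

\begin{corollary}\label{cor:routing}
For every $G$ and $h$, one can construct in $\tO(m)$ time a routing scheme $R$ for the pairs at distance at most $h$. With high probability its paths have length at most $h\cdot\plog$, and $\cg(\D,R)\le\plog\cdot\opt^{(h)}(\D)$ for all demands $\D$ on these pairs. A path can be sampled in $\tO(m)$ time.
\end{corollary}
\begin{proof}
Route each pair by the sparsifier to which it is assigned. The congestion is at most $\alpha\Lambda_h(\D)$. Now apply~\eqref{eq:split}.
\end{proof}

\begin{corollary}\label{cor:estimate}
Let $G$ have unit capacities and lengths. In $\tO(m)$ time one can give every node a label of $\plog$ bits, such that with high probability the following holds. For every set of $k\le\poly(n)$ packets, the labels of their endpoints determine the optimal $\con+\dil$ up to a factor $\plog$, in $\tO(k)$ time.
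\end{corollary}
\begin{proof}
Build the sparsifiers for all powers of two $h\le2n$. For each of them, the label of $v$ records whether $v\in U$, and the names and capacities of the sets that contain $v$. Let $\D$ be the demand of the packets. Output $\min_h(h+\Lambda_h(\D))$.

Taking $h$ just above the optimal dilation, \eqref{eq:split} shows that the output is at most $\plog$ times the optimum. Conversely, fix any $h$ with $\Lambda_h(\D)<\infty$. Sample the paths independently as in Corollary~\ref{cor:routing} and remove their cycles. The dilation is at most $\beta h$. By a Chernoff bound, the congestion is $O(\alpha\Lambda_h(\D)+\log n)$ with high probability.
\end{proof}

The next proof follows R\"acke and Schmid~\cite{RS19} in embedding a hypercube-like network for each set of the tree, and uses Valiant's trick~\cite{VB81} inside it.

\begin{corollary}\label{cor:tables}
Let $G$ have unit capacities and lengths. In polynomial time one can give every node $v$ a table of $\deg(v)\cdot\plog$ bits and a label of $\plog$ bits, such that with high probability they implement, for every $h$, an $h$-hop oblivious routing with $\plog$ hop stretch and congestion approximation. A packet needs only $h$, the label of its destination, random bits, and a header of $\plog$ bits.
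\end{corollary}
\begin{proof}
Round $h$ up to a power of two. By~\eqref{eq:split} it suffices to implement one sparsifier with congestion $\plog\cdot\load(\D)$. The \emph{ports} of $S\in\calS$ are the $\cp(S)$ edges of $\delta(S)\setminus F$, each located at its end in $S$.

\step{Rings.} For every non-singleton $S\in\calS$, list the ports of its children, one child after another, followed by the ports of $S$ itself. Number these positions by $\mathbb Z_N$. Add a \emph{link} from each position $z$ to $z+2^i$ for every $2^i<N$.

View all links as a demand. A link of $S$ can leave a set $S'\in\calS$ only if $S'\subsetneq S$. Every position of $S$ located in such an $S'$ is a port of $S'$, and each port appears at most twice. Each position has $O(\log n)$ links, and $S'$ has $O(\log n)$ ancestors. So the links have load $O(\log^2n)$.

Sample one path from $R$ for each link and remove its cycles. With high probability each edge lies on $O(\alpha\log^2n)$ of these paths. A node stores the next edge of every path through it. For each of its ports it also stores the positions, the links, the ring sizes, and the interval of each ring that holds the ring's own ports. The label of $t$ records whether $t\in U$. For each set containing $t$, it also records the name of the set and its interval in its parent's ring.

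\step{Forwarding.} A packet follows the tree path from $\{s\}$ to $\{t\}$. For every set on this path except the top one, it visits a uniformly random port. Two consecutive such ports appear in a common ring. The packet moves from the first port to a uniformly random position of the ring, and from there to the second port. Each move follows the binary expansion of the difference of the positions, lowest bit first. In total the packet uses $O(\log^2n)$ links, each of length at most $\beta h$.

A port of $S'$ is chosen by an expected amount of at most $\D[S']/\cp(S')\le\load(\D)$. Consider the moves from a port $x$ to a random position, and a fixed link from $z$ to $z+2^i$. Such a move uses the link only if its lowest $i$ bits sum to $z-x$ modulo $N$. The difference is uniform, so these probabilities sum to at most $1$ over all $x$. The moves from a random position to a port are symmetric, with the bits from $i$ upward in place of the lowest bits. So each link carries $O(\load(\D))$ in expectation, and each edge carries $O(\alpha\log^2n)\cdot\load(\D)$.
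\end{proof}

\section{Computational Aspects}\label{sec:compute}
It remains to implement the oracle in nearly linear time. A general minimum-cost flow algorithm~\cite{CKL22} would cost an $m^{o(1)}$ factor. We instead use Lemma~\ref{lem:hierarchy} to build its own oracle.

\begin{definition}
Let $\tl\ge\ell$, and let $G_\theta$ be the subgraph of edges with $\tl_e\le\theta$. We say that $\tl$ \textbf{$\alpha$-tames} $G$ if the following holds for every power of two $\theta\ge1$. Every demand that can be routed in $G_\theta$ with congestion $1$ can be routed in $G$ with congestion $\alpha$, along paths of $\ell$-length at most $\alpha\theta$.
\end{definition}

\subsection{Flows in a tamed graph}
In the next lemma, $\alpha$ affects the running time but not the quality of the output. This keeps errors from accumulating in Section~\ref{sec:bootstrap}.

\begin{lemma}\label{lem:flow}
Let $\tl$ $\alpha$-tame $G$ for some $\alpha=\plog$, and let $H\ge1/2$ be a power of two. Let $G'$ arise from $G$ by adding $\tO(m)$ nodes and edges, each new edge having $\tl_e>H$. Given $b\in\R^{V(G')}$, a budget $B>0$, and $\eta=1/\plog$, put
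\[
K=\Big\{f\in\R^{E(G')}:\ |f_e|\le c_e\text{ for all }e,\quad\sum_e\tl_e|f_e|\le B\Big\}.
\]
In $\tO(m)$ time one can find, with high probability, one of the following.
\begin{itemize}
\item[(i)] A vector $\Psi$ with $\ip{\Psi}{b}>\max_{f\in K}\ip{\Psi}{\partial f}$.
\item[(ii)] A decomposition $b=\partial f+\partial g+r'$ with $f\in K$ and $\|r'\|_1\le\eta B/H$. Here $g$ is a flow on $\tO(m)$ \textbf{virtual edges} between nodes of $G$. These edges have known lengths, and $g$ has cost at most $\eta B$. The amounts on all virtual edges can be routed simultaneously in $G$ with congestion $\eta$, each along paths no longer than its virtual edge.
\end{itemize}
\end{lemma}

\begin{proof}
For each $\theta\in\{1/2,1,2,\dots,H\}$, compute a tree $\calS_\theta$ for $G_\theta$ by Theorem~\ref{thm:rst}, treating the new nodes as isolated. The graph $G_{1/2}$ has no edges. Let $d$ bound the depths. We treat the sets of different trees as distinct. For $S\in\calS_\theta$, write $\theta_S=\theta$ and let $c_S$ be the capacity of the edges of $G_\theta$ that leave $S$. Put $\gamma=\eta/(C\alpha\rho^2\log n)$ for a large constant $C$.

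We first find either $\Psi$, or an $f\in K$ whose residual $r=b-\partial f$ satisfies
\begin{equation}\label{eq:small}
\sum_{S\in\calS_\theta}\big(|r(S)|-\gamma c_S\big)_+\le\gamma B/\theta\qquad\text{for every }\theta .
\end{equation}

\step{Inner loop.} Fix a distribution $p$ on the sets with $c_S>0$, and let $y_S=p_S/c_S$. Given $f\in K$ with residual $r$, call $S$ \emph{cheap} if $c_S>0$, $|r(S)|\le4c_S$, and $y_S\le\theta_S/B$. Give $S$ the price $\pi_S=y_S$ if it is cheap, and $\pi_S=\theta_S/B$ otherwise. Define
\[
\psi=\sum_S\pi_S\,\mathrm{sign}(r(S))\,\mathbf 1_S,\qquad\nu(f)=\ip{\psi}{r}=\sum_S\pi_S|r(S)| .
\]
We look for an $f\in K$ with $\nu(f)\le\gamma/3$.

The difference of $\psi$ across an edge $e$ has one term for each set that $e$ leaves. Let $u'_e$ collect the terms with $e\in G_{\theta_S}$ and $|r(S)|>4c_S$, and let $u_e$ collect the others. Then $\ip{\psi}{\partial f'}=\ip{u+u'}{f'}$ for every flow $f'$. For $f'\in K$ we have
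\begin{equation}\label{eq:exception}
|\ip{u'}{f'}|\le\sum_{S:\,|r(S)|>4c_S}\pi_Sc_S\le\nu(f)/4 .
\end{equation}
An edge leaves at most $2d$ sets of each tree. The scales $\theta<\tl_e$ therefore contribute at most $4d\tl_e/B$ to $|u_e|$. Each of the remaining terms of $u_e$ has price at most $y_S$. Thus
\[
|u_e|\le w_e:=\frac{4d\tl_e}B+\sum_{S:\ e\in\delta(S),\ e\in G_{\theta_S}}y_S .
\]
The weights $w$ do not depend on $f$, and $\sum_ew_e|f'_e|\le4d+1$ for all $f'\in K$.

Write a flow as $f^+-f^-$ with $f^\pm\ge0$, imposing the constraints of $K$ on $f^++f^-$. Use the coordinates $w_ef^\pm_e/(4d+1)$. The feasible set then lies in the unit $\ell_1$ ball, and the linear function $\ip{u}{\cdot}$ has coefficients at most $4d+1$. On this set the negative entropy is $1$-strongly convex in $\ell_1$ and has range $O(\log n)$. So follow-the-regularized-leader~\cite{Sha12} produces $f_1,\dots,f_T\in K$, with associated vectors $\psi_t,u_t,u'_t$, such that
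\[
\sum_t\ip{u_t}{f-f_t}\le O\big(d\sqrt{T\log n}\big)\qquad\text{for all }f\in K .
\]
Each step takes $\tO(m)$ time. Given the multiplier of the budget constraint, the leader has a closed form on each edge. Binary search finds the multiplier to inverse polynomial accuracy, which changes the bound negligibly.

Let $\Psi=\sum_t\psi_t$. By~\eqref{eq:exception}, every $f\in K$ satisfies
\[
\ip{\Psi}{b-\partial f}=\sum_t\big(\nu(f_t)-\ip{u_t+u'_t}{f-f_t}\big)\ge\frac12\sum_t\nu(f_t)-O\big(d\sqrt{T\log n}\big).
\]
Take $T=O(d^2\gamma^{-2}\log n)$ large enough. Then either some $\nu(f_t)\le\gamma/3$, or $\Psi$ is as in (i).

\step{Outer loop.} Give weight $1$ to each of the $N$ sets with $c_S>0$. Repeat the following $T'=\lceil12\gamma^{-1}\ln(N+2)\rceil$ times. Run the inner loop with $p$ proportional to the weights. If it returns $f$, multiply the weight of each cheap set by $1+|r(S)|/(4c_S)$.

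Each round multiplies the total weight by at most $1+\gamma/12$. We have $1+x\ge2^x$ on $[0,1]$. So for each $S$, the rounds in which $S$ is cheap contribute at most
\[
\frac{4\ln(N+2)/T'+\gamma/3}{\ln2}\cdot c_S\le\gamma c_S
\]
to the average of $|r(S)|$ over all rounds. In every round, the sets of $\calS_\theta$ that are not cheap have $\sum|r(S)|\le\gamma B/(3\theta)$. Hence the average of the $T'$ flows satisfies~\eqref{eq:small}.

\step{Splitting the residual by scale.} View $\calS_\theta$ as a forest whose leaves are the nodes. Send from each $S$ to its parent the amount $r(S)$, clipped to $[-\gamma c_S,\gamma c_S]$. The roots have $c_S=0$ and send nothing. By~\eqref{eq:small}, the net outflow differs from $r$ at the leaves, and from $0$ elsewhere, by at most $2\gamma B/\theta$ in total. Decompose this flow into paths and discard those that do not join two leaves. The net outflow of the remaining paths is $r-r_\theta$, where
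\[
\|r_\theta\|_1\le2\gamma B/\theta\qquad\text{and}\qquad|(r-r_\theta)(S)|\le\gamma c_S\quad\text{for all }S\in\calS_\theta .
\]
In particular $r_{1/2}=r$.

Suppose a vector $x$ sums to zero on every root. Pair its positive and negative mass from the bottom of the forest upward. This gives, in $\tO(m)$ time, a demand $\D$ on $O(n)$ pairs with $\D[S]=|x(S)|$ and $|\D|=\|x\|_1/2$. By Theorem~\ref{thm:rst}, $r-r_\theta$ is therefore the net outflow of a flow in $G_\theta$ of congestion $\rho\gamma$.

Now let $\theta\ge1$. Since $G_{\theta/2}\subseteq G_\theta$, the difference $x=r_{\theta/2}-r_\theta$ is the net outflow of a flow in $G_\theta$ of congestion $2\rho\gamma$. So $|x(S)|\le2\rho\gamma c_S$ for all $S\in\calS_\theta$. Pair up $x$ as above to get a demand $\D_\theta$. It has $|\D_\theta|\le3\gamma B/\theta$ and can be routed in $G_\theta$ with congestion $2\rho^2\gamma$. By tameness, it can be routed in $G$ with congestion $2\alpha\rho^2\gamma$ along paths of length at most $\alpha\theta$.

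Let the pairs of $\D_\theta$ be virtual edges of length $\alpha\theta$, and put $r'=r_H$. Each of the $O(\log n)$ scales contributes cost at most $3\alpha\gamma B$. By the choice of $\gamma$, this gives (ii).
\end{proof}

\begin{lemma}\label{lem:oracle}
If $\tl$ $\alpha$-tames $G$ for some $\alpha=\plog$, then $(G,\tl)$ has an oracle that runs in $\tO(m)$ time. Its matchings can be routed with congestion $2$ along paths of length at most $100h$, and have $|M|\ge\tau/2$.
\end{lemma}
\begin{proof}
Add nodes $s$ and $t$ to $G^+$. Join $s$ to each $x\in X_0$, and $t$ to each $x\in X_1$, by an edge of capacity $a(x)$ and length $h$. Apply Lemma~\ref{lem:flow} with $H=h/2$, $b=\tau(\mathbf 1_s-\mathbf 1_t)$, $B=10h\tau$, and $\eta=1/200$.

\step{Case (i).} Scale $\Psi$ so that $\Psi(s)-\Psi(t)=1$. Let $\Delta_e$ be the absolute difference of $\Psi$ across $e$. By linear programming duality, some $\lambda\ge0$ satisfies
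\[
\lambda B+\sum_ec_e(\Delta_e-\lambda\tl_e)_+=\max_{f\in K}\ip{\Psi}{\partial f}<\tau .
\]
Then $\lambda<1/(10h)$, so $y_e=(10\Delta_e-\tl_e/h)_+$ satisfies $\ip{c}{y}\le10\tau$. Every path from $s$ to $t$ has length at least $10$ under $\tl/h+y$. Let $Z$ contain each $x$ whose edge to $s$ or $t$ has $y\ge1$. For $x\notin Z$ that edge has length at most $2$ under $\tl/h+y$. So $Z$ and the restriction of $y$ to $G^+$ form a cut.

\step{Case (ii).} We have $\|r'\|_1\le\tau/10$, and $f+g$ has cost at most $11h\tau$. Decompose $f+g$ into paths and cycles. The paths from $s$ to $t$ carry at least $0.9\tau$. Among them, those longer than $100h$ carry at most $0.11\tau$; discard these. Discard also paths whose amounts are below a small inverse polynomial. Each remaining path starts with an edge to some $x\in X_0$ and ends with an edge from some $x'\in X_1$. Let $M$ consist of these pairs. Replacing the virtual edges by their routings shows that $M$ has the stated properties.
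\end{proof}

\subsection{Taming a graph}\label{sec:bootstrap}
\begin{lemma}\label{lem:tame}
In $\tO(m)$ time one can sample polynomially bounded lengths $\tl\ge\ell$ with $\E\tl\le3\ell$ that, with high probability, $\plog$-tame $G$.
\end{lemma}
\begin{proof}
Let $c_{\min}=\min_ec_e$. Obtain $G^t$ from $G$ by adding a node $o$, joined to every node by an edge of length $1$ and capacity $\lambda_t=c(E)/2^t$. Choose $T=O(\log n)$ with $\lambda_T\le c_{\min}/n^5$. Let $\Gamma$ be a power of two of order $CT\log^3n$, for a large constant $C$. Put $\alpha=\kappa\Gamma$, where $\kappa$ is the factor from Lemma~\ref{lem:hierarchy}. We compute lengths $\tl^t$ that $\alpha$-tame $G^t$, for $t=0,\dots,T$.

\step{The start.} Take $\tl^0=\ell$. A demand of congestion $1$ in $G^0$ has amount at most $2\lambda_0$ at each node of $G$. So it can be routed through $o$ with congestion $2$ and length $2$.

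\step{One step.} The capacities of $G^{t+1}$ are between half of those of $G^t$ and those of $G^t$. Hence $\tl^t$ $2\alpha$-tames $G^{t+1}$, and Lemma~\ref{lem:oracle} gives an oracle for $(G^{t+1},\tl^t)$. For each power of two $\theta$ with $1\le\theta\le n\max_e\ell_e$, apply Lemma~\ref{lem:hierarchy} with $h=\Gamma\theta$, and call the deleted set $F_\theta$. Define
\[
\tl^{t+1}=\tl^t+\sum_\theta\theta\cdot\mathbf 1_{F_\theta} .
\]
An edge with $\tl^{t+1}_e\le\theta$ is not in $F_\theta$. So a demand that can be routed on such edges with congestion $1$ has load at most $1$. By property (a), it can be routed with congestion $\kappa$ and length $\kappa\Gamma\theta$. For larger $\theta$, every simple path is already short enough. Thus $\tl^{t+1}$ $\alpha$-tames $G^{t+1}$, with the same $\alpha$ as before.

Each of the $O(\log n)$ scales adds $O(\log^2n)\cdot\tl^t_e/\Gamma$ to the expected length of $e$. Hence $\E[\tl^{t+1}\mid\tl^t]\le(1+1/T)\tl^t$, and so $\E\tl^T\le3\ell$.

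\step{Removing $o$.} Let $\tl$ be the restriction of $\tl^T$ to $G$, and let $\D$ have congestion $1$ in $G_\theta$. Add $c_{\min}/n^2$ to each positive entry of $\D$. The new demand has congestion at most $2$ in $G_\theta$. So it can be routed in $G^T$ with congestion $2\alpha$ and length $\alpha\theta$. The total amount that passes through $o$ is at most $2\alpha n\lambda_T\le c_{\min}/(2n^2)$. Every pair therefore sends at least half of its amount inside $G$. Doubling that part shows that $\tl$ $4\alpha$-tames $G$.
\end{proof}

\subsection{Making the paths explicit}
\begin{lemma}\label{lem:explicit}
Suppose $b$ is the net outflow of a flow of congestion at most $1$ and cost at most $B$, for a given polynomially bounded $B$. In $\tO(m)$ time one can find, with high probability, a flow with net outflow $b$, congestion at most $3$, and cost at most $13B$.
\end{lemma}
\begin{proof}
Sample $\tl$ by Lemma~\ref{lem:tame}. With probability at least $1/2$, the promised flow has $\tl$-cost at most $6B$. Apply Lemma~\ref{lem:flow} with $G'=G$, budget $6B$, $\eta=1/48$, and $H$ a large polynomial. If the promised flow lies in $K$, then outcome (i) is impossible. So we reach outcome (ii) within $O(\log n)$ independent attempts.

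The vector $\partial g$ can be routed in $G$ with congestion $1/48$ and cost $B/8$. The vector $r'$ sums to zero. For large $H$ it can be routed along a spanning tree with congestion $1/4$ and cost $B/4$. Hence $2(b-\partial f)$ again satisfies the hypothesis of the lemma.

Repeat with this vector, using fresh samples. After $O(\log n)$ rounds we have flows $f_0,f_1,\dots$ such that $\sum_i2^{-i}f_i$ has congestion at most $2$ and cost at most $12B$. It routes $b$ up to an inverse polynomial remainder, which we route along a spanning tree.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:delete}]
Sample $\tl$ by Lemma~\ref{lem:tame}, and take the oracle of Lemma~\ref{lem:oracle}. We make it explicit as follows.

When it returns a matching $M$, let $b(x)=M(x)$ on $X_0$ and $b(x)=-M(x)$ on $X_1$. Then $b/2$ can be routed in $G^+$ with congestion $1$ and cost $50h|M|$. Lemma~\ref{lem:explicit}, applied to $G^+$, gives a flow for $b$ of congestion $6$ and cost $1300h|M|$. Decompose it with dynamic trees. The paths of length at most $2600h$ carry at least $|M|/2\ge\tau/4$. After discarding those with tiny amounts, their endpoints form a matching as in Definition~\ref{def:oracle}. Replaying the decomposition gives the required access to the paths.

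Now apply Lemma~\ref{lem:hierarchy}, with its length bound set to a power of two of order $Ch\log^2n$. Since $\E\tl\le3\ell$, a large enough constant $C$ gives $\Pr[e\in F]\le\ell_e/h$. Properties (a), (b), and (c) follow, with $\kappa$ increased by a factor $O(\log^2n)$.
\end{proof}

\end{document}
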